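# The Layered Query Complexity of Tensor Estimation and the Optimality of Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study rank-one non-symmetric estimation of a tensor of order $p$ by a statistician who has unlimited computing power but sees the tensor only through adaptively chosen linear queries. For each $1\le k<p$ we find the optimal mean-square error when the number of queries lies between $n^k$ and $n^{k+1}$. It is obtained from the replica-symmetric potential by replacing the interaction term with its Taylor polynomial of degree $k$. The case $k=1$ shows that approximate message passing is optimal among all algorithms that use $o(n)$ gradient evaluations, and that any such algorithm does better only with exponentially small probability. The case $k=p$ is the known Bayes-optimal formula.

## I. Introduction

In rank-one tensor estimation one recovers $p$ vectors, each of dimension of order $n$, from a noisy copy of their tensor product. Two error curves are attached to the Bayesian version of this problem. The first is the minimum mean-square error, which is read off the global optimum of a replica-symmetric potential. Barbier, Macris and Miolane [1] established the underlying formula for the mutual information by a recursion on the order of the tensor. Formulas of this kind are now known at every finite rank [2], and for matrices of slowly growing rank [3]. The second curve is the error of approximate message passing (AMP), which is read off the first fixed point of state evolution [4], [5]. The curves often differ. The main question left by this theory is whether the second curve is a real barrier or only a weakness of one algorithm.

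The closest results concern matrices. Celentano, Montanari and Wu [6] and Montanari and Wu [7] proved that AMP is optimal among first-order methods whose number of iterations stays bounded as $n\to\infty$. There are also sharp results for low-degree polynomials [8], [9]. Lower bounds for general adaptive algorithms were obtained for matrix-vector products [10], for rounds of linear measurements [11], and for tensor algorithms with bounded memory [12]. Those bounds give the order of magnitude of a resource rather than the attainable error.

Here we settle the question for every algorithm that accesses the tensor through linear queries, with no restriction on its computations or its memory. With $o(n^2)$ queries nothing beats AMP. Larger budgets reveal a staircase: the optimal error can change only when the budget crosses a power of $n$, and we compute it on every step. AMP and the Bayes estimator are the first and last steps. To our knowledge, both the optimality of AMP over polynomially many adaptive steps and the intermediate formulas are new.

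The proof rests on the layered structure emphasized in [1]. Contracting $p-k$ modes of the tensor against current estimates leaves estimation problems of order $k$. We show that $o(n^{k+1})$ queries cannot collect signal outside these contractions. We then interpolate along a path chosen by the algorithm itself, and control the free energy along that path.

Several ingredients are borrowed. Orthogonalizing adaptive queries goes back to [13] and [10]. Forcing concentration by a weak Gaussian side channel is used in [1], and in the form of stochastic localization in [14]. Treating the free energy as a solution of a Hamilton–Jacobi equation is due to Mourrat [15], see also [2], and our comparison lemma is modeled on monotone difference schemes [16]. Expansions of the covariance around a center appear in Subag's work on spin glasses [17].

## II. Setting and results

### A. Non-symmetric tensor estimation by queries

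Fix $p\ge2$ and $\lambda>0$. For $a\in[p]$, let $\mathbf U_a\in\mathbb R^{n_a}$, with $n_a/n\to\alpha_a>0$, have i.i.d. entries of law $P_a$. The $\mathbf U_a$ are independent, and each $P_a$ has bounded support and is not a point mass. Put $x_a=\mathbf U_a/\sqrt n$ and $T=x_1\otimes\dots\otimes x_p$. The data are

$$Y=\sqrt{\lambda n}\,T+Z,\qquad Y_a=\sqrt{r_an}\,x_a+Z_a\quad(a\in[p]),\tag{1}$$

where all noise entries are independent standard Gaussians. The vector $r\in\mathbb R_+^p$ measures side information, and $r=0$ is the model of [1].

An *algorithm with $K$ queries* is given $Y_1,\dots,Y_p$. It then chooses $K$ tensors $A_1,\dots,A_K$ in turn and receives the exact values $\langle A_t,Y\rangle$. Each $A_t$ is an arbitrary, possibly random, function of everything seen so far. The algorithm outputs estimates $x_a^{\rm alg}$ and $T^{\rm alg}$.

Inequalities between vectors, and the operations $\wedge,\vee,(\cdot)_+$, are coordinatewise. We write $\mathbf 1=(1,\dots,1)$, and $|\cdot|$ for the Euclidean norm.

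### B. Variational formulas for the optimal error

For $U\sim P_a$ and $z\sim\mathcal N(0,1)$, let $\rho_a=\alpha_a\mathbb EU^2$ and

$$\psi_a(s)=2\alpha_a\,\mathbb E\ln\int e^{suU+\sqrt s\,uz-su^2/2}\,dP_a(u).$$

Then $\psi_a'(s)=\alpha_a\mathbb E\big[\mathbb E[U\mid\sqrt sU+z]^2\big]$ increases to $\rho_a$, and $\psi_a''$ is positive and bounded. Put $\psi(s)=\sum_a\psi_a(s_a)$ and $\psi^*(m)=\sup_{s\ge0}\{s\cdot m-\psi(s)\}$. For $m,\mu\in[0,\rho]$ define

$$H(m)=\lambda\prod_am_a,\qquad H_\mu(m)=\lambda\sum_{S\subseteq[p],\,|S|\le k}\ \prod_{a\in S}(m_a-\mu_a)\prod_{b\notin S}\mu_b .$$

Thus $H_\mu$ is the Taylor polynomial of $H$ of degree $k$ at $\mu$. The replica-symmetric potential and its truncation are

$$\Phi^r(m)=H(m)+r\cdot m-\psi^*(m),\qquad \Phi^r_\mu(m)=H_\mu(m)+r\cdot m-\psi^*(m).$$

Call $\mu$ *$k$-stable* (for $r$) if $\psi^*(\mu)<\infty$ and

$$\Phi^r_\mu(m)\le\Phi^r(\mu)\quad\text{for all }m\in[\mu,\rho].$$

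There is a least $k$-stable point $\mu^{(k)}(r)$, and it is non-decreasing in $r$ (Lemma A.1). Let $\mu^\pm=\lim_{\theta\downarrow0}\mu^{(k)}(r\pm\theta\mathbf 1)$. The two limits agree outside a countable subset of each line parallel to $\mathbf 1$.

**Theorem II.1 (Converse).** *Let $1\le k<p$, $r\ge0$ and $\delta>0$. There is $c>0$ such that, for $n$ large, every algorithm with at most $cn^{k+1}$ queries satisfies*

$$\mathbb P\big(|x_a^{\rm alg}-x_a|^2\le\rho_a-\mu_a^+-\delta\big)\le e^{-cn}\quad(a\in[p]),$$

$$\mathbb P\Big(|T^{\rm alg}-T|^2\le\prod_a\rho_a-\prod_a\mu_a^+-\delta\Big)\le e^{-cn}.$$

**Theorem II.2 (Achievability).** *Let $1\le k<p$, let all $r_a>0$, and let $K/n^k\to\infty$. There are algorithms with $K$ queries such that*

$$\limsup\mathbb E|x_a^{\rm alg}-x_a|^2\le\rho_a-\mu_a^-,\qquad\limsup\mathbb E|T^{\rm alg}-T|^2\le\prod_a\rho_a-\prod_a\mu_a^- .$$

So for almost every $r$, and any budget $n^k\ll K\ll n^{k+1}$, the optimal error on $x_a$ converges to $\rho_a-\mu^{(k)}_a(r)$.

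**Remark II.3 (The two ends).** A point is $1$-stable exactly when $\mu\ge\nabla\psi(r+\nabla H(\mu))$, apart from coordinates where $r+\nabla H(\mu)$ vanishes. For $r>0$, $\mu^{(1)}$ is therefore the limit of the state evolution recursion of AMP started at $0$. For $k=p$ we have $H_\mu=H$. By Lemma A.1(ii), $\mu^{(p)}$ is then the least global maximizer of $\Phi^r$, which is the Bayes-optimal formula of [1], [2].

**Remark II.4 (Algorithms covered).** A gradient of the log-likelihood costs $O(n)$ queries, and a single-site Monte Carlo update costs one. With $k=1$, Theorem II.1 therefore covers a small multiple of $n$ steps of any gradient method, including power iteration, discretized Langevin dynamics and AMP. It also covers a small multiple of $n^2$ steps of Glauber dynamics or simulated annealing. By a union bound it covers $e^{cn/2}$ separate runs of such methods, even if the best run is selected with knowledge of the signal.

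**Remark II.5 (Two examples).** Both are checked in Appendix C.

- If $p\ge3$, the priors are centered and $r=0$, then $\mu^+=0$ for every $k<p$ and every $\lambda$. Any non-trivial estimation then needs a positive fraction of $n^p$ queries.
- All the steps can be distinct. Take $\alpha_a=1$ and $U=1+\xi/\sqrt q$ with $\xi\sim\mathrm{Bernoulli}(q)$. Put $\gamma=2q\ln(1/q)$ and $\lambda=\ell\gamma$, and let $q\to0$ with $0<r=o(\gamma)$. Then $\mu^{(k)}\to\mathbf 1$ if $\ell<\ell_k$, and $\mu^{(k)}\to2\cdot\mathbf 1$ if $\ell>\ell_k$, where $\ell_k=p/\sum_{j=1}^k\binom pj$. For $p=3$ the thresholds are $1$, $1/2$ and $3/7$.

**Remark II.6 (Scope).** These are bounds on access to the data. They do not prove hardness for polynomial-time algorithms that read the whole tensor. We do not determine the error inside the windows $K\asymp n^k$. The procedure of Theorem II.2 computes posterior means and is not claimed to be efficient.

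## III. Proofs

We argue along subsequences and extract further ones freely. Fix $k<p$ and a deterministic algorithm with $K=o(n^{k+1})$ queries. Fix also an event $\mathcal E$, determined by the signal and the data (1), with $\ln\mathbb P(\mathcal E)=-o(n)$.

**All expectations and posteriors are taken under $\mathbb Q=\mathbb P(\cdot\mid\mathcal E)$.** For random quantities, $o(1)$ and $O(1)$ are meant in $\mathbb Q$-probability. Exponential concentration gives $|x_a|^2=\rho_a+o(1)$.

### A. Free energy and overlap concentration

#### 1) Transcripts

Realize (1) through the processes

$$Y(\tau)=\tau\sqrt{\lambda n}\,T+W(\tau),\qquad\eta_a(s)=s\sqrt n\,x_a+W_a(s),$$

where $W$ and the $W_a$ are independent Brownian motions. Thus $Y=Y(1)$, and $Y_a$ is equivalent to $\eta_a(r_a)$. *Side information at level $s\in\mathbb R_+^p$* means the paths $\eta_a$ up to the times $s_a$. Unless $\mathcal E$ is the sure event, we only use levels $s\ge r$.

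To *measure* an orthogonal projection $\Pi$ is to watch $\Pi Y(\tau)$ for $0\le\tau\le1$. We only measure mutually orthogonal projections, each determined by earlier observations. Under $\mathbb P$, the noise seen is then a Brownian motion independent of the signal.

A *transcript* $\mathcal F$ consists of side information at some level $s_0$, such measurements (the last one possibly unfinished), and *messages*. Messages are finite-valued functions of the signal and of the past, with total entropy $O(\ln n)$.

For $s\ge s_0$, let $\bar x_a(s)$ and $\bar T(s)$ be the posterior means given $\mathcal F$ and side information at level $s$. Put

$$m_a(s)=|\bar x_a(s)|^2,\qquad f(s)=\tfrac2n\ln L .$$

Here $L$ is the density of these observations with respect to the measure under which the processes are pure noise and the messages have counting measure. Up to a factor $-2$, $f$ is the unaveraged free energy.

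For the empty transcript,

$$f(s)=\psi(s)+o(1).\tag{2}$$

Indeed, under $\mathbb P$ the density is a product of independent factors, so (2) holds outside an exponentially unlikely event. Passing to $\mathbb Q$ multiplies the density by $\mathbb P(\mathcal E\mid\text{observations})/\mathbb P(\mathcal E)$. The logarithm of this ratio is at most $-\ln\mathbb P(\mathcal E)$ and has non-negative $\mathbb Q$-mean, so it is $o(n)$.

#### 2) Increments

**Lemma III.1.** *Suppose the observer goes on to watch $dy_t=\Pi_t(\sqrt n\,\xi\,dt+dW_t)$ and to receive messages. Here $\xi$ is $\sqrt\lambda\,T$ or $x_a$, the projections $\Pi_t$ are predictable, and $G=\int\Pi_tdt$ has bounded norm. Denote the values before and after by $f,\bar\xi$ and $f',\bar\xi'$. Then*

$$o(1)\le f'-f\le\min\{\langle\xi,G\xi\rangle,\langle\bar\xi',G\bar\xi'\rangle\}+o(1).$$

*If $G$ is known at the start and $\langle G\bar\xi,\xi-\bar\xi\rangle=o(1)$, then also $f'-f\ge\langle\bar\xi,G\bar\xi\rangle+o(1)$.*

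*Proof.* We use two classical facts.

First, a $\mathbb P$-Brownian motion has under $\mathbb Q$ a drift whose expected energy is at most $2\,\mathrm{KL}(\mathbb Q\|\mathbb P)$ [18]. So in the filtration that also contains the signal, $dW=\sqrt n\,b_tdt+dW^{\mathbb Q}$ with $\mathbb E\int|b_t|^2dt\to0$. All vectors here are taken in the range of $\Pi_t$.

Second, let $g_t$ be the conditional mean of $\Pi_t\xi+b_t$ given the observer's past. Then $d\widehat W=dy-\sqrt n\,g_tdt$ is Brownian, and the log-density increases by $\sqrt n\int g\cdot dy-\frac n2\int|g|^2$ [19]. Hence

$$f'-f=\int|g|^2+\frac2{\sqrt n}\int g\cdot d\widehat W+\frac2n\sum\ln\mathbb Q(\text{message}\mid\text{past}).$$

The quantity $\mathbb E\int|g|^2$ is bounded. The sum is non-positive and has mean $-O(\ln n)$. Therefore $f'-f=\int|g|^2+o(1)$.

For predictable $h$ with $\mathbb E\int|h|^2$ bounded,

$$\int h\cdot(\Pi_t\xi-g)=n^{-1/2}\int h\cdot d(\widehat W-W^{\mathbb Q})-\int h\cdot b\longrightarrow0\quad\text{in }L^1 .$$

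With $h=g$ this gives $\int|g|^2=\int g\cdot\Pi_t\xi+o(1)$. Conditioning on the final observations gives the same identity with $\bar\xi'$ in place of $\xi$. Cauchy–Schwarz yields both upper bounds.

With $h=\Pi_t\bar\xi$ we get $\int h\cdot g=\langle\bar\xi,G\bar\xi\rangle+o(1)$, and Cauchy–Schwarz yields the last claim. ∎

#### 3) Spreading of the posterior

For a given transcript, $\mathbb E\sum_am_a(s)$ is non-decreasing in $s$. Along a subsequence it converges to a monotone function $v$ at every continuity point of $v$. We call these points *good*. All but countably many points of each line parallel to $\mathbf 1$ are good.

Write $y^S=\bigotimes_{a\in S}y_a$. The next lemma says that posterior fluctuations in $|S|$ modes are spread over order $n^{|S|}$ directions. It is the source of the exponents in Theorem II.1.

**Lemma III.2 (Spreading).** *Let $s$ be good, $\tilde x_a=x_a-\bar x_a(s)$ and $S\ne\emptyset$. Let $\Pi\succeq0$ be an operator on $\bigotimes_{a\in S}\mathbb R^{n_a}$, known to the observer at level $s$, with $\|\Pi\|=O(1)$ and $n^{-|S|}\operatorname{tr}\Pi=o(1)$. Then $\langle\tilde x^S,\Pi\tilde x^S\rangle=o(1)$.*

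*Proof.* We induct on $|S|$. Take $\beta>0$ such that $s'=s+\beta\mathbf 1$ is good, and put $y_a=x_a-\bar x_a(s')$. We have $\mathbb E\sum_a|y_a-\tilde x_a|^2\to v(s')-v(s)$, which can be made arbitrarily small. So it suffices to prove $\Pi^{1/2}y^S=o(1)$.

The vectors $\zeta_a=(W_a(s_a')-W_a(s_a))/\sqrt{\beta n}$ are independent $\mathcal N(0,I/n)$, and they are independent of $\Pi$. Hence $\Pi^{1/2}\zeta^S=o(1)$. By Jensen's inequality the same holds for its posterior mean at level $s'$. Let $\bar\zeta_a$ be the posterior mean of $\zeta_a$ at that level. Since $\zeta_a+\sqrt\beta\,x_a$ is observed,

$$\zeta_a=\bar\zeta_a-\sqrt\beta\,y_a .\tag{3}$$

This settles $|S|=1$.

Apply that case at the good point $s'$, with $\Pi$ the projection on the top eigenvector of the posterior covariance of $x_a$. This covariance has operator norm $o(1)$ and bounded trace, so its Frobenius norm is $o(1)$.

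For $R\neq\emptyset$, the squared norm of the posterior mean of $y^R$ is the posterior mean of $\prod_{a\in R}y_a\cdot y_a'$, where $y'$ is a second sample. It is therefore $o(1)$. By (3), the posterior mean of $\zeta^R$ is $\bar\zeta^R+o(1)$. Consequently

$$\langle\bar\zeta^R,\Pi'\bar\zeta^R\rangle=o(1)\tag{4}$$

for every $\Pi'$ that satisfies the hypotheses of the lemma for the set $R$ at level $s$.

Now expand

$$\zeta^S=\sum_{R\subseteq S}(-\sqrt\beta)^{|S\setminus R|}\,\bar\zeta^R\otimes y^{S\setminus R}$$

and apply $\Pi^{1/2}$. The left side is $o(1)$, and so is the term $R=S$, by (4).

For $\emptyset\ne R\ne S$, contract $\Pi$ on both sides with $\bar\zeta^R$. The result is an operator on the modes $S\setminus R$ that is known at level $s'$ and has norm $O(1)$. Its trace equals $n^{|S\setminus R|}\langle\bar\zeta^R,\Pi'\bar\zeta^R\rangle$, where $\Pi'=n^{-|S\setminus R|}\operatorname{tr}_{S\setminus R}\Pi$. By (4), the induction hypothesis applies at $s'$, so this term is $o(1)$ too. The remaining term $R=\emptyset$ must then be $o(1)$. ∎

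Contracting with $\bar x^{S^c}$ shows that, at a good point,

$$\Pi(\tilde x^S\otimes\bar x^{S^c})=o(1)\quad\text{for every known projection $\Pi$ of rank }o(n^{|S|}).\tag{5}$$

Expand $T=\bigotimes_a(\bar x_a+\tilde x_a)$ and use projections of rank one. This gives $\langle A,T-\bigotimes_a\bar x_a\rangle=o(1)$ for every known bounded tensor $A$. Choosing $A=\bar T-\bigotimes_a\bar x_a$ and taking expectations, we obtain

$$\bar T=\bigotimes_a\bar x_a+o(1),\qquad\langle A,T-\bar T\rangle=o(1).\tag{6}$$

### B. The layered interpolating model

#### 1) Construction

Given subspaces $V_a\subseteq\mathbb R^{n_a}$ with orthogonal projections $\pi_a$, put

$$B(V)=\sum_{|S|\le k}\ \bigotimes_{a\in S}(I-\pi_a)\otimes\bigotimes_{b\notin S}\pi_b .$$

This is the projection on the span of the product tensors with at least $p-k$ factors in their respective $V_a$. It increases with $V$, and its rank is $O(n^k)$ when the $V_a$ have bounded dimension.

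Fix $\epsilon>0$ and $J_0\le\infty$. Start from the empty transcript, with $V^0_a=\{0\}$ and $B_0=0$. Round $j=1,2,\dots$ has three parts.

1. **Epoch.** If $j\le J_0$, nothing happens. Otherwise the algorithm runs. Each query is replaced by its normalized component $A$ orthogonal to everything measured so far, and is skipped if that component is zero. Measuring $A$ determines the answer to the original query. Before $A$ is measured, a message says whether the sum of $\langle A,T\rangle^2$ over the present epoch, this query included, exceeds $\epsilon$. If it does, the epoch is *interrupted* and the query is postponed to the next epoch. Otherwise the epoch continues until the algorithm halts. Call the resulting transcript $\mathcal F_j^0$.
2. **Update.** Choose a level $r_j$, above the previous one, that is good for $\mathcal F_j^0$, and reveal the side information up to it. Set $\hat x^j_a=\bar x_a(r_j)$, $V^j_a=V_a^{j-1}+\mathbb R\hat x_a^j$ and $B_j=B(V^j)$.
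3. **Completion.** Enlarge the measured subspace so that it contains the range of $B_j$, by measuring one further projection $\Pi_j$. Call $\mathcal F_j^\tau$ the transcript at time $\tau\in[0,1]$ of this measurement.

All levels lie on the line $r+\mathbb R\mathbf 1$. The messages of an epoch are determined by its length and by whether it was interrupted, so their entropy is $O(\ln n)$.

#### 2) Passage to the limit

Choose a translate $\mathcal D$ of the rational lattice of $\mathbb R^p$ whose points are good for all the $\mathcal F_j^\tau$ with $\tau$ rational, wherever these are defined. Almost every translate will do.

By (2) and Lemma III.1, the following countably many variables are tight:

- the values $f_j^\tau(s)$ and $m_j^\tau(s)$, for $s\in\mathcal D$;
- the vectors $(|\hat x_a^j|^2)_a$;
- the indicators of interruption.

Pass to a joint limit in law and keep the same names. Denote by $\mu_j$ the limit of $(|\hat x_a^j|^2)_a$, and put $\mu_0=0$, $f_j=f_j^1$ and $f_0=\psi$. Relations that hold up to $o(1)$ become almost sure relations between these random limits. In particular, we never need the free energy to concentrate.

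If $\bar x_a'$ is a posterior mean based on more data than a good one $\bar x_a$, Lemma III.2 gives $\bar x_a\cdot\bar x_a'=|\bar x_a|^2+o(1)$. So in the limit $m_j^\tau(s)$ is non-decreasing in $s$, and $\mu_j$ is non-decreasing in $j$. Lemma III.1, applied to side information, gives for rational $h>0$

$$h\,m_a(s)\le f(s+he_a)-f(s)\le h\,m_a(s+he_a).$$

Each $f_j^\tau$ therefore extends to an *admissible* function on $\{s\ge r_j\}$. By this we mean a Lipschitz function whose vector of right partial derivatives $Df$ takes values in $[0,\rho]$, is non-decreasing and is right-continuous. Here $Df(s)$ is the limit of $m(s')$ as $s'\in\mathcal D$ decreases to $s$. Since $r_j$ is good,

$$Df_j^0(r_j)=\mu_j,\qquad Df_j^\tau\ge\mu_j .\tag{7}$$

#### 3) Sum rules

Expand $H_{\mu_j}-H_{\mu_{j-1}}$ around $\mu_j$ as in Lemma A.1(i), with coefficients $c_S\ge0$, and define

$$\Delta_j(m)=\sum_{|S|\le1}c_S\prod_{a\in S}(m_a-\mu_{j,a})+\sum_{2\le|S|\le k}c_S\prod_{a\in S}(m_a-\mu_{j,a})_+ .\tag{8}$$

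This equals $H_{\mu_j}-H_{\mu_{j-1}}$ on $\{m\ge\mu_j\}$, and everywhere if $k=1$. We call a function of the form (8) an *increment*, of size $\|\Delta\|=\sum_Sc_S$. We have $\|\Delta_j\|\le C|\mu_j-\mu_{j-1}|$, and hence $\sum_j\|\Delta_j\|\le C$.

**Lemma III.3 (Sum rules).** *Almost surely, on $\{s\ge r_j\}$ and for rational $\tau<\tau'$:*

- *(a)* $f_{j-1}\le f_j^0\le f_{j-1}+\lambda\epsilon$, *with* $f_j^0=f_{j-1}$ *if* $j\le J_0$;
- *(b)* $0\le f_j^{\tau'}-f_j^\tau\le(\tau'-\tau)\Delta_j(Df_j^{\tau'})$;
- *(c)* $f_j-f_{j-1}\le\Delta_j(Df_j)$;
- *(d)* $f_j^{\tau'}-f_j^\tau\ge(\tau'-\tau)\Delta_j(Df_j^\tau)$ *if* $j\le J_0$.

*Moreover, at most $\prod_a\rho_a/\epsilon$ epochs are interrupted.*

*Proof.* Part (a) is Lemma III.1 with the bound $\langle\xi,G\xi\rangle\le\lambda\epsilon$.

By Lemma III.2, the projection of $x_a$ on $V_a^i$ is $\hat x_a^i+o(1)$. The same is then true of every later posterior mean of $x_a$. Using (6) and $B_{j-1}\preceq B_j$, at any good point after the $j$-th update we get

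$$\lambda|(B_j-B_{j-1})\bar T|^2=\Delta_j(m)+o(1),\qquad\lambda|(B_j-B_{j-1})T|^2=\Delta_j(\rho)+o(1).\tag{9}$$

Similarly, with $\tilde x_a=x_a-\hat x_a^j$,

$$(I-B_j)T=\sum_{|S|>k}\tilde x^S\otimes(\hat x^j)^{S^c}+o(1).$$

Let $\Pi$ be any projection of rank $o(n^{k+1})$ that is known at the $j$-th update and satisfies $\Pi B_{j-1}=0$. By (5), $\Pi(I-B_j)T=o(1)$. The same holds with $\bar T$ in place of $T$, by conditioning. Hence

$$\lambda|\Pi\bar T|^2\le\Delta_j(m)+o(1),\qquad\lambda|\Pi T|^2\le\Delta_j(\rho)+o(1).\tag{10}$$

For (b), use (10) with $\Pi=\Pi_j$ in Lemma III.1. For (c), use it with the projection on everything measured during round $j$, whose rank is at most $K+O(n^k)$. If $j\le J_0$ then $\Pi_j=B_j-B_{j-1}$, and (d) follows from (9), (6) and the last claim of Lemma III.1. This proves (b)–(d) on $\mathcal D$, and right-continuity extends them to all $s$.

If epoch $j$ is interrupted, apply (10) to the span of its queries and of the postponed one. This gives $\lambda\epsilon\le\Delta_j(\rho)$. Finally, $\sum_j\Delta_j(\rho)\le H(\rho)$. ∎

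### C. Matching bounds

We first solve the rounds in which the algorithm is idle.

**Proposition III.4.** *For $1\le j\le J_0$, $\mu_j$ is the largest maximizer of $\Phi^{r_j}_{\mu_{j-1}}$ on $[\mu_{j-1},\rho]$. In particular it is deterministic. Moreover,*

$$f_j(s)=\max_{m\in[\mu_j,\rho]}\Phi^s_{\mu_j}(m)\qquad(s\ge r_j).\tag{11}$$

*If $J_0=\infty$ and $r'\le r_j<r''$ for all $j$, then*

$$\mu^{(k)}(r')\le\lim_j\mu_j\le\mu^{(k)}(r'').\tag{12}$$

*Proof.* Formula (11) holds for $j=0$, because $H_0=0$. Assume it for $j-1$. The description of $\mu_j$ follows from (7) and Lemma B.1. Put

$$u^\tau(s)=\max_{m\in[\mu_{j-1},\rho]}\{\Phi^s_{\mu_{j-1}}(m)+\tau\Delta_j(m)\}.$$

Restrict $\tau$ to multiples of $1/N$. Then $(u^\tau)$ satisfies both inequalities of Lemma B.2 by Lemma B.1, and $(f_j^\tau)$ satisfies both by (b) and (d). Apply Lemma B.2 in each direction and let $N\to\infty$. This gives $f_j=u^1$.

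By (7), the largest maximizer in $u^1$ is at least $\mu_j$. So we may restrict the maximum to $[\mu_j,\rho]$, which gives (11).

By induction, Lemma A.1(ii) gives $\mu_j\le\mu^{(k)}(r'')<\rho$. For $m\ge\lim_j\mu_j$, pass to the limit in $\Phi^{r_j}_{\mu_{j-1}}(m)\le\Phi^{r_j}_{\mu_{j-1}}(\mu_j)$. This shows that $\lim_j\mu_j$ is $k$-stable for $\lim_jr_j$, hence for $r'$. ∎

**• Upper bound on the error: proof of Theorem II.2.** Take $\mathcal E$ to be the sure event, $J_0=\infty$, and levels between $r-\beta\mathbf 1$ and $r$. Side information at these levels can be simulated from the $Y_a$.

The first $j$ rounds use no messages and $O(n^k)$ queries, so they form a legitimate algorithm. Its estimates $\hat x_a^j$ and $\bigotimes_a\hat x_a^j$ have limiting errors $\rho_a-\mu_{j,a}$ and $\prod_a\rho_a-\prod_a\mu_{j,a}$, by (6). Use (12), let $j\to\infty$, and then let $\beta\to0$. The construction is available along a subsequence of any subsequence, so the theorem follows. ∎

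**• Lower bound on the error: proof of Theorem II.1.** More side information can only help. By raising $r$ slightly along $\mathbf 1$, we may therefore assume that $r$ is regular in the sense of Lemma A.1(iv). Write $\mu^*=\mu^{(k)}(r)$, and drop the superscript $r$ from the potentials.

Suppose the theorem fails. Then along a subsequence there are algorithms with $K=o(n^{k+1})$ whose success event $\mathcal E$ has probability $e^{-o(n)}$. Fixing their random seeds, we may take them deterministic. We run the construction under $\mathbb P(\cdot\mid\mathcal E)$, with levels strictly between $r$ and $r+\beta\mathbf 1$.

Fix a small $\kappa>0$. We claim that if $\beta$ is small, $J_0$ is large and $\epsilon$ is small, then almost surely

$$|\mu_j-\mu^*|\le\kappa\qquad\text{for all }j\ge J_0.\tag{13}$$

Below, $\omega$ denotes deterministic quantities that these choices make arbitrarily small, uniformly in $j$. The constants $C$ do not depend on $\kappa$.

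By (12) and regularity, $|\mu_{J_0}-\mu^*|\le\omega$. Now let $j>J_0$, and assume (13) for the earlier indices.

*Step 1: an upper bound on $f_j^0$.* Put $\Psi=\Phi_{\mu_{J_0}}+\sum_{J_0<i<j}\Delta_i$ on $[\mu_{J_0},\rho]$. We split each round $i$ with $J_0<i<j$ into steps for Lemma B.2, in one of two ways.

- If $|\mu_i-\mu_{i-1}|\le\sqrt\epsilon$, the whole round is one step, by (c).
- Otherwise, by (a), the epoch is a step with zero increment and error $\lambda\epsilon$. By (b), the completion is $\lceil\epsilon^{-1/2}\rceil$ equal steps with no error.

The second case occurs at most $C\epsilon^{-1/2}$ times. So every step has size at most $C\sqrt\epsilon$, and the errors add up to at most $C\sqrt\epsilon$. Starting from (11), compare with the functions of Lemma B.1, and use (a) once more for epoch $j$. For every $\sigma\ge0$ we obtain

$$f_j^0(r_j+\sigma)\le\max_m\{\Psi(m)+\sigma\cdot m\}+C\epsilon^{1/6}+C\beta .$$

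*Step 2: a lower bound on $f_j^0$.* By (7), (a), (b) and (11),

$$f_j^0(r_j+\sigma)\ge f_{J_0}(r_j)+\sigma\cdot\mu_j\ge\Phi(\mu^*)-\omega+\sigma\cdot\mu_j .$$

Together with Step 1, this gives

$$\Phi(\mu^*)\le\inf_{\sigma\ge0}\max_m\{\Psi(m)+\sigma\cdot(m-\mu_j)\}+\omega .\tag{14}$$

*Step 3: conclusion of the induction.* Let $w=(\mu_j-\mu^*)_+$, and let $c_0$ be the constant in (16).

If $k=1$, then $\Psi=\Phi_{\mu_{j-1}}$, which is concave. By the minimax theorem and (16), the inf-max in (14) equals

$$\max_{m\ge\mu_j}\Phi_{\mu_{j-1}}(m)\le\Phi(\mu^*)-c_0|w|^2 .$$

Hence $|w|^2\le\omega$.

If $k\ge2$, Lemma A.1(i) gives $\Delta_i(m)\le C|\mu_i-\mu_{i-1}|(\kappa+|m-\mu^*|)^2$, and the factors $|\mu_i-\mu_{i-1}|$ add up to at most $C\kappa$. For small $\kappa$, (16) then implies

$$\Psi(m)\le\Phi(\mu^*)-\tfrac{c_0}2|m-\mu^*|^2+C\kappa^3 .$$

Taking $\sigma=c_0w$ in (14) gives $|w|^2\le C\kappa^3+\omega$.

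In both cases $|w|\le\kappa/2$. Since also $\mu_j\ge\mu_{J_0}\ge\mu^*-\omega\mathbf 1$, this proves (13).

Finally, take an integer $J>J_0+\prod_a\rho_a/\epsilon$. By Lemma III.3, with probability tending to one some epoch after $J_0$ and up to $J$ is uninterrupted, so the algorithm has halted. Its output is then a function of the data available at the $J$-th update.

By (13) and (6), the minimum mean-square errors given those data are at least $\rho_a-\mu_a^*-\kappa-o(1)$ for $x_a$, and $\prod_a\rho_a-\prod_a\mu_a^*-C\kappa-o(1)$ for $T$. For small $\kappa$ this contradicts the fact that the algorithm succeeds with $\mathbb Q$-probability one. ∎

## Appendix

### A. Stable points

**Lemma A.1.**

*(i) If $\mu\le\nu$, then*

$$H_\nu(m)-H_\mu(m)=\sum_{|S|\le k}c_S\prod_{a\in S}(m_a-\nu_a),\qquad0\le c_S\le C|\nu-\mu|^{k+1-|S|}.$$

*(ii) If $\nu$ is $k$-stable for $r'$, and $\mu\le\nu$, $r\le r'$, $m\ge\mu$, then*

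$$\Phi^r_\mu(m)\le\Phi^r_\mu(m\wedge\nu)-(r'-r)\cdot(m-\nu)_+ .\tag{15}$$

*(iii) The least $k$-stable point exists, is smaller than $\rho$ in every coordinate, and is non-decreasing in $r$.*

*(iv) Call $r>0$ regular if $\theta\mapsto\mu^{(k)}(r+\theta\mathbf 1)$ is differentiable at $0$. This holds almost everywhere on each line parallel to $\mathbf 1$. For regular $r$ and $\mu^*=\mu^{(k)}(r)$, there is $c_0>0$ such that, for all $\mu$ near $\mu^*$ and all $m\in[\mu,\rho]$,*

$$\Phi^r_\mu(m)\le\Phi^r(\mu^*)-c_0|m-\mu^*|^2 .\tag{16}$$

*Proof.* (i) The difference is the Taylor polynomial of degree $k$, at $\nu$, of $H-H_\mu$. The latter is a polynomial in $m-\mu$ with non-negative coefficients and only terms of degree greater than $k$.

(ii) Use in turn the supermodularity of $\Phi_\mu^r$ on $[\mu,\rho]$, part (i), and the stability of $\nu$:

$$\Phi^r_\mu(m)-\Phi^r_\mu(m\wedge\nu)\le\Phi^r_\mu(m\vee\nu)-\Phi^r_\mu(\nu)\le\Phi^r_\nu(m\vee\nu)-\Phi^r_\nu(\nu)\le-(r'-r)\cdot(m-\nu)_+ .$$

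(iii) The point $\bar\mu=\nabla\psi(r+\nabla H(\rho))<\rho$ is stable, because $\Phi^r_{\bar\mu}$ is non-increasing on $[\bar\mu,\rho]$. Applying (15) twice shows that the minimum of two stable points is stable. The stable points below $\bar\mu$ form a compact set, so there is a least one. A point stable for $r'$ is stable for every $r\le r'$, which gives monotonicity.

(iv) Monotone functions are differentiable almost everywhere. Stability gives $\nabla\Phi^r(\mu^*)\le0$. Since $r>0$, this forces $\mu_a^*>\psi_a'(0)$, so $\psi^*$ is smooth near $\mu^*$.

Suppose $\partial_a\Phi^r(\mu^*)<0$, and put $\mu=\mu^*-he_a$ with $h>0$ small. On the segment $[\mu,\mu^*]$ we have $\Phi^r_\mu=\Phi^r$, which is decreasing there. By (15), $\mu$ would be stable, contradicting minimality. So $\nabla\Phi^r(\mu^*)=0$, and the same holds for every positive $r$.

Differentiating this identity along $\mathbf 1$ gives $M\dot\mu=\mathbf 1$, where $M=-\nabla^2\Phi^r(\mu^*)$ and $\dot\mu\ge0$. The matrix $M$ is symmetric with non-positive off-diagonal entries. So $\dot\mu>0$, and $\operatorname{diag}(\dot\mu)M\operatorname{diag}(\dot\mu)$ is strictly diagonally dominant with positive diagonal. Hence $M\succ0$. Since $\Phi^r_\mu\le\Phi^r$ on $[\mu,\rho]$, this proves (16) for $m$ near $\mu^*$.

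By (15), every maximizer of $\Phi^r_{\mu^*}$ on $[\mu^*,\rho]$ lies below $\mu^{(k)}(r+\theta\mathbf 1)$ for all $\theta>0$. So $\mu^*$ is the only maximizer. Compactness and upper semicontinuity give (16) for the remaining $m$. ∎

### B. A comparison principle

**Lemma B.1.** *Let $\Psi$ be upper semicontinuous and supermodular on $[\mu,\rho]$. Then $u(s)=\max_m\{\Psi(m)+s\cdot m\}$ is admissible, and $Du(s)$ is the largest maximizer. If $\Delta$ is an increment, then $\Psi+\Delta$ is again supermodular, and its function $u'$ satisfies*

$$u+\Delta(Du)\le u'\le u+\Delta(Du').$$

*Proof.* By Topkis's theorem [20], the maximizers form a compact lattice whose largest element is non-decreasing in $s$. That element gives the right partial derivatives of the convex function $u$, and it is right-continuous by upper semicontinuity. The inequalities follow by testing each maximum at the maximizer of the other. ∎

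**Lemma B.2.** *Let $\Delta^1,\dots,\Delta^N$ be increments with $\|\Delta^i\|\le d\le1$ and $\sum_i\|\Delta^i\|\le C$. Let $g_i,h_i$ be admissible on a common orthant, with $g_0=h_0$, $|g_i-g_{i-1}|\le Cd$, and*

$$g_i\ge g_{i-1}+\Delta^i(Dg_{i-1}),\qquad h_i\le h_{i-1}+\Delta^i(Dh_i)+\varepsilon_i .$$

*Then $h_N\le g_N+\sum_i\varepsilon_i+C'd^{1/3}$.*

*Proof.* Put $t=d^{1/3}$ and $l=d^{2/3}$. Let $\tilde g_i(s)$ and $\tilde D_i(s)$ be the averages of $g_i$ and $Dg_i$ over the segment $\{s+\theta\mathbf 1:0\le\theta\le t\}$. Then $g_i\le\tilde g_i\le g_i+Ct$.

All coordinates of $Dg_{i-1}$ are non-decreasing along this segment. So Chebyshev's integral inequality and Jensen's inequality, applied to each term of (8), give

$$\tilde g_i\ge\tilde g_{i-1}+\Delta^i(\tilde D_{i-1}).$$

Monotonicity of $Dg_{i-1}$ also gives

$$l^{-1}\big(\tilde g_{i-1}(s+le_a)-\tilde g_{i-1}(s)\big)\le\tilde D_{i-1,a}(s+l\mathbf 1)\le\tilde D_{i-1,a}(s)+Cl/t .$$

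Let $M_i=\sup(h_i-\tilde g_i)$, which is finite by induction. At a point $s$ within $d$ of this supremum,

$$D_ah_i(s)\le l^{-1}\big(h_i(s+le_a)-h_i(s)\big)\le\tilde D_{i-1,a}(s)+Cl/t+Cd/l .$$

The increment $\Delta^i$ is non-decreasing and $C\|\Delta^i\|$-Lipschitz. Therefore

$$h_i(s)-\tilde g_i(s)\le M_{i-1}+\varepsilon_i+C\|\Delta^i\|d^{1/3}.$$

Let $s$ approach the supremum and sum over $i$, using $M_0\le0$. ∎

### C. The examples of Remark II.5

*Centered priors.* Here $\psi_a'(s)\le Cs$, so $\partial_a\psi^*(m)\ge m_a/C$. Take $\nu=\epsilon\mathbf 1$, $r=\epsilon^2\mathbf 1$, $m\ge\nu$ and $t=|m-\nu|_\infty$. For $p\ge3$ and $k<p$,

$$\Phi^r_\nu(m)-\Phi^r(\nu)\le C'(\epsilon^2t+\epsilon t^2)-(\epsilon t+t^2/2)/C .$$

This is non-positive for small $\epsilon$. So $\mu^{(k)}(\epsilon^2\mathbf 1)\le\epsilon\mathbf 1$, and $\mu^+=0$ at $r=0$.

*Two-point priors.* At signal-to-noise ratio $\sigma\gamma$, the posterior log-odds of $\xi=1$, given $\xi=1$, are $(\sigma-1)\ln(1/q)+O(\sqrt{\ln(1/q)})$. Hence $\psi_a'(\sigma\gamma)$ tends to $1$ for $\sigma<1$ and to $2$ for $\sigma>1$. This is the scalar all-or-nothing effect of [21]. It follows that $\partial_a\psi^*/\gamma\to1$ on $(1,2)$.

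With $y=m-\mathbf 1$, the function $\Phi^r_{\mathbf 1}/\gamma$ converges on $[0,1)^p$, up to a constant, to

$$\ell\sum_{1\le|S|\le k}\prod_{a\in S}y_a-\sum_ay_a\ \le\ (\ell/\ell_k-1)\sum_ay_a .$$

The inequality is an equality at $y=\mathbf 1$. If $\ell<\ell_k$, the same estimate shows that $(1+\epsilon)\mathbf 1$ is $k$-stable for small $\epsilon$ and then small $q$. If $\ell>\ell_k$, the limit has its unique maximum on $[0,1]^p$ at $y=\mathbf 1$. Then (15) with $\mu=\mathbf 1$ forces every stable point to approach $2\cdot\mathbf 1$.
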